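\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kv}{K_0(\mathrm{Var}_k)}
\newcommand{\Ko}{K_0(\mathcal V_k)}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Chow}{\mathrm{Chow}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ind}{\operatorname{ind}}
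\newcommand{\bl}{\operatorname{Bl}}


\title[Virtual Betti numbers and the Ax--Grothendieck theorem]
{Virtual Betti numbers and the Ax--Grothendieck theorem over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct virtual Betti numbers that detect the degrees of the
closed points of a variety over any field. They imply that, for every
endomorphism $f$ of a variety $X$, the index of the variety of pairs
$x\ne x'$ with $f(x)=f(x')$ divides the index of $X\setminus f(X)$,
up to a power of the characteristic. They also show that injective
endomorphisms are surjective on rational points over every perfect
field whose absolute Galois group is a pro-$\ell$ group, with $\ell$
different from the characteristic. This contains the theorems of Ax
and Grothendieck and of Borel and Kurdyka. Conversely, if all
injective piecewise regular self-maps over a field are surjective,
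then its Galois group is the product of a pro-$\ell$ group and a
procyclic group.
\end{abstract}

\maketitle

Let $f$ be an endomorphism of a variety $X$ over a field $k$, and
suppose that $f$ is injective on $X(k)$. If $k$ is algebraically
closed, then $f$ is surjective on $X(k)$, by Ax \cite{ax} and
Grothendieck (\cite{EGA}, 10.4.11). The same holds over $\R$. This was
proved, by topological methods, for affine space by
Bia\l ynicki-Birula and Rosenlicht \cite{BR}, for nonsingular
varieties by Borel \cite{borel}, and in general by Kurdyka
\cite{kurdyka}; see also Parusi\'nski \cite{parusinski}. Over $\Q$ the
map $x\mapsto x^3$ is a counterexample.

We prove a form of the theorem that is valid over every field. Write
$\ind$ for the greatest common divisor of the degrees of the closed
points, and let $C_f$ be the complement of the diagonal in
$X\times_XX$, the fibre product of $f$ with itself. Then, for every
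endomorphism $f$,
\begin{equation*}
\ind(C_f)\quad\text{divides}\quad \ind\bigl(X\setminus f(X)\bigr),
\end{equation*}
up to a power of the characteristic. The full statement, Theorem
\ref{main}, also controls the residue fields of the preimages. It
implies that injective endomorphisms are surjective on $k$-points
whenever the degrees of all finite extensions of $k$ are powers of one
prime $\ell\ne\operatorname{char}k$. Algebraically closed fields and
real closed fields are of this kind.

Our starting point is the work of McCrory and Parusi\'nski \cite{MP}.
They extended the mod 2 Betti numbers to additive invariants of real
varieties, and deduced that the class of a real variety in the
Grothendieck ring determines the dimension of its real locus. Over a
general field there is no such locus whose cohomology could be taken.
We use instead algebraic cycles modulo numerical equivalence mod
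$\ell^r$. The resulting virtual Betti numbers show that the class of
any variety, possibly singular or noncomplete, determines its index,
again up to a power of the characteristic. In the last section we show
that the index cannot in general be replaced by the existence of a
rational point, and we find necessary conditions on the Galois group
for this replacement to be possible.

Several of the ideas used here are due to others. Numerical
equivalence with finite coefficients, and its relation to anisotropic
varieties, is central to Vishik's theory of isotropic motives
\cite{vishik}. For smooth projective varieties and $r=1$ our numbers
count Tate summands, as in \cite{DQ}. The extension of invariants of
Chow motives to all varieties by weight complexes is due to Gillet and
Soul\'e \cite{GS} and to Bondarko \cite{bondarko0}, \cite{bondarkop}.
Deducing surjectivity from a positive additive invariant goes back to
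the counting argument of Ax and Grothendieck. Over $\R$ it can be done
with Fichou's extension \cite{fichou} of the invariants of \cite{MP}.
What we add is the positivity theorem (Theorem \ref{degree}) and the
invariance theorem (Theorem \ref{invariance}) that make this argument
work over any field.

A variety over $k$ will be a reduced separated $k$-scheme of finite
type. We put $e=1$ if $\operatorname{char}k=0$ and
$e=\operatorname{char}k$ otherwise.

\section{The index and the Grothendieck ring}
\label{index}

In Sections \ref{index}--\ref{injective} we fix a prime $\ell\ne e$
and a power $m=\ell^r$, $r\geq1$.

\begin{defn}\label{ind}
The \emph{index} $\ind(A)$ of a constructible subset $A$ of a variety
is the greatest common divisor of the degrees $\deg x=[k(x):k]$ of the
closed points $x\in A$. Thus $\ind(A)=0$ if and only if $A$ is empty.
We call $A$ \emph{anisotropic} (mod $m$) if $m$ divides $\ind(A)$, and
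\emph{isotropic} otherwise.
\end{defn}

A variety that maps to an anisotropic variety is anisotropic. If $Z$
is a finite $k$-scheme supported on an anisotropic set, then $m$
divides $\dim_k\mathcal O(Z)$.

Base change to the perfect closure of $k$ is a universal
homeomorphism, and it changes the degrees of closed points only by
powers of $e$. We therefore assume in Sections
\ref{index}--\ref{injective} that $k$ is perfect. Over an imperfect
field all our invariants are defined by this base change, and
Corollary \ref{indexinv} and Theorem \ref{main} follow from the
perfect case.

The following fact is well known (\emph{cf.} \cite{GLL}).

\begin{lem}\label{moving}
If $X$ is smooth and irreducible and $U\subset X$ is a nonempty open
subset, then $\ind(U)=\ind(X)$.
\end{lem}

\begin{proof}
Let $x$ be a closed point of $X\setminus U$. Choose an irreducible
curve that passes through $x$, is smooth at $x$, and meets $U$. On its
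smooth complete model, $x$ is linearly equivalent to a divisor all of
whose points map to $U$. Hence $\ind(U)$ divides $\deg x$.
\end{proof}

\begin{defn}\label{dimm}
The \emph{$m$-dimension} $\dim_mX$ is the largest dimension of an
isotropic, smooth, irreducible, locally closed subvariety of $X$. It
is $-\infty$ if there is no such subvariety, that is, if $X$ is
anisotropic.
\end{defn}

By a stratification we mean a finite partition into smooth irreducible
locally closed subvarieties. For any stratification, $\dim_mX$ is the
largest dimension of an isotropic stratum. Indeed, a subvariety as in
Definition \ref{dimm} has a dense open subset contained in one
stratum, and this stratum is isotropic by Lemma \ref{moving}.

\begin{example}\label{special}
The field $k$ is called \emph{$\ell$-special} if the degree of every
finite extension of $k$ is a power of $\ell$. For instance, the fixed
field of a Sylow $\ell$-subgroup of the absolute Galois group of any
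perfect field is $\ell$-special. Over such a field, $X$ is isotropic
mod $\ell$ if and only if $X(k)\ne\emptyset$. By Lemma \ref{moving}
the rational points are dense in every isotropic stratum. So
$\dim_\ell X$ is the dimension of the Zariski closure of $X(k)$.
\end{example}

Let $\Kv$ be the Grothendieck ring of varieties over $k$, and let
$\LL=[\A^1]$. Every constructible set has a class in $\Kv$. We denote
by $\Ko$ the quotient of $\Kv$ by the ideal spanned by the varieties
without rational points. For $k=\R$ this is the ring studied in
\cite{MP}.

\section{The numerical Poincar\'e polynomial}
\label{poincare}

Let $P$ be a smooth projective variety. Intersection numbers define a
homomorphism $\CH_i(P)\to\Hom(\CH^i(P),\Z/m)$, whose image we denote
by $N_i(P)$. These numbers can be computed mod $m$ in the \'etale
cohomology of $P_{\bar k}$, so $N_i(P)$ is a finite group. The
following properties are immediate:
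\begin{enumerate}
\item[(N1)] $N_i(P)=0$ unless $0\leq i\leq\dim P$.
\item[(N2)] If $P$ is anisotropic, then $N_i(P)=0$ for all $i$.
\item[(N3)] If $P$ is irreducible of dimension $n$, then $N_n(P)$ is
generated by the fundamental class and has order $m/\gcd(m,\ind P)$.
\end{enumerate}

In characteristic zero the lengths of these groups can be extended to
additive invariants by Bittner's theorem \cite{bittner}, as is done
for Betti numbers in \cite{MP}. We shall also need transfers along
finite morphisms, so we extend the groups themselves.

Put $\Lambda=\Z[1/e]$. Let $\DM$ be Voevodsky's triangulated category
of geometric motives over $k$ with coefficients in $\Lambda$, and let
$\Chow\subset\DM$ be the full subcategory of Chow motives. We use the
following results. For (M1)--(M3) see \cite{voevodsky}, \S4, and, in
positive characteristic, \cite{kelly}.
\begin{enumerate}
\item[(M1)] Every variety $X$ has a motive with compact supports
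$M^c(X)\in\DM$, equal to its Chow motive if $X$ is smooth and
projective. We have $M^c(X\times\A^1)=M^c(X)(1)[2]$. For $Z$ closed in
$X$ there is a distinguished triangle
\begin{equation*}
M^c(Z)\to M^c(X)\to M^c(X\setminus Z)\to M^c(Z)[1].
\end{equation*}
\item[(M2)] The motive $M^c(X)$ is represented by the presheaf that
assigns to a smooth variety $S$ the cycles on $S\times X$ whose
components are quasi-finite and dominant over a component of $S$.
Push-forward of cycles along a proper morphism $g$, and pull-back of
cycles along a flat quasi-finite morphism $g$, induce morphisms $g_*$
and $g^*$ of motives. The first two arrows in (M1) are of this form.
\item[(M3)] There is an isomorphism
$\CH_n(X)\otimes\Lambda=\Hom(\Lambda(n)[2n],M^c(X))$, compatible with
these pull-backs.
\item[(M4)] (Bondarko \cite{bondarko0}; \cite{bondarkop}, \S3.) The
category $\Chow$ generates $\DM$ as a triangulated category. There is
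an exact functor $w:\DM\to K^b(\Chow)$, with values in the homotopy
category of bounded complexes, that takes a Chow motive to itself
placed in degree $0$.
\item[(M5)] (Hironaka, Gabber; see \cite{bondarkop}, \S1.2.) Every
smooth irreducible variety has a dense open subset $U$ admitting a
finite flat morphism $g:V\to U$ of degree prime to $\ell$, where $V$
is a dense open subset of a smooth irreducible projective variety $P$.
\end{enumerate}

For a Chow motive $M$, let $N_i(M)$ be the image of the map
\begin{equation*}
\Hom(\Lambda(i)[2i],M)\to
\Hom\bigl(\Hom(M,\Lambda(i)[2i]),\Z/m\bigr)
\end{equation*}
given by composition. This extends the definition above to an additive
functor from $\Chow$ to finite $\Z/m$-modules, and
$N_i(M(1)[2])=N_{i-1}(M)$. For $M\in\DM$, let $H_i^j(M)$ be the $j$th
cohomology group of the complex $N_i(w(M))$. These groups are finite,
and almost all of them vanish. For each fixed $i$, a distinguished
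triangle gives a long exact sequence in $j$. We write
\begin{equation*}
H_i^j(X)=H_i^j(M^c(X)),\qquad H_i(X)=\bigoplus_jH_i^j(X).
\end{equation*}

\begin{prop}\label{homology}
Let $X$ be a variety of dimension $n$.
\begin{enumerate}
\item[(a)] $H_i(X)=0$ unless $0\leq i\leq n$.
\item[(b)] If $X$ is anisotropic, then $H_i(X)=0$ for all $i$.
\item[(c)] If $X$ is smooth and irreducible, then $H_n^j(X)=0$ for
$j\neq0$, and $H^0_n(X)$ is cyclic of order $m/\gcd(m,\ind X)$.
\end{enumerate}
\end{prop}

\begin{proof}
We prove (a) and (b) by induction on $n$. By (M1) and the inductive
hypothesis we may remove from $X$ any closed subvariety of smaller
dimension. So it suffices to treat $X=U$, with $g:V\to U$ and
$V\subset P$ as in (M5). Let $d$ be the degree of $g$. The identity
$g_*g^*=d$ holds for cycles, hence for motives by (M2). Since $d$ is
invertible mod $m$, the map $g^*:H_i(U)\to H_i(V)$ is injective. There
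is an exact sequence
\begin{equation}\label{loc}
H_i^j(P\setminus V)\to H_i^j(P)\to H_i^j(V)\to H_i^{j+1}(P\setminus V).
\end{equation}
Here $H_i^0(P)=N_i(P)$, and $H_i^j(P)=0$ for $j\ne0$. Thus (a) follows
from (N1) and the inductive hypothesis. If $U$ is anisotropic, then so
is $V$, hence so is $P$ by Lemma \ref{moving}, and hence so is
$P\setminus V$. Thus (b) follows from (N2) and the inductive
hypothesis.

To prove (c) we may again take $X=U$, by (a) and Lemma \ref{moving}.
By (a) and \eqref{loc}, restriction is an isomorphism
$H_n(P)\to H_n(V)$. By (M3), the fundamental cycle of $U$ defines a
map $\Z/m=H_n^0(\Lambda(n)[2n])\to H_n^0(U)$. Let $\mu_U$ be the image
of $1$, and define $\mu_V$ and $\mu_P$ in the same way. Then
\begin{equation*}
g^*\mu_U=\mu_V=\mu_P|_V,
\end{equation*}
and this element generates $H_n(V)$ by (N3). So the injection
$g^*:H_n(U)\to H_n(V)$ is onto, and $H_n(U)=H_n^0(U)\simeq N_n(P)$.
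Finally, $\ind P=\ind V$ is a multiple of $\ind U$ and a divisor of
$d\cdot\ind U$. Hence $\gcd(m,\ind P)=\gcd(m,\ind U)$.
\end{proof}

\begin{defn}
The $i$th \emph{numerical virtual Betti number} of $X$ mod $m$ is
\begin{equation*}
\nu_i(X)=\sum_j(-1)^j\operatorname{length}H_i^j(X).
\end{equation*}
We call $\nu(X,t)=\sum_i\nu_i(X)t^i$ the \emph{numerical Poincar\'e
polynomial} of $X$.
\end{defn}

\begin{thm}\label{degree}
The numerical Poincar\'e polynomial defines a group homomorphism
$\Kv\to\Z[t]$ with the following properties:
\begin{enumerate}
\item[(a)] $\nu_i(X)=\operatorname{length}N_i(X)$ if $X$ is smooth and
projective,
\item[(b)] $\nu(X\times\A^1,t)=t\,\nu(X,t)$,
\item[(c)] $\nu(X,t)=0$ if $X$ is anisotropic; otherwise $\nu(X,t)$
has degree $\dim_mX$ and positive leading coefficient.
\end{enumerate}
\end{thm}

\begin{proof}
The same formula defines a Laurent polynomial $\nu(M,t)$ for every
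$M\in\DM$, and it is additive on distinguished triangles. So
additivity and (a) follow from (M1). The equality
$\nu(M(1)[2],t)=t\,\nu(M,t)$ holds for Chow motives, and hence for all
$M$ by (M4). This gives (b).

For (c), stratify $X$. By Proposition \ref{homology}, an anisotropic
stratum contributes zero to $\nu(X,t)$, while an isotropic stratum of
dimension $n$ contributes a polynomial of degree $n$ with positive
leading coefficient.
\end{proof}

Letting $m$ vary, we obtain the following.

\begin{cor}\label{indexinv}
Let $k$ be any field. If $[X]=[Y]$ in $\Kv[\LL^{-1}]$, then
$\dim_mX=\dim_mY$ for all prime powers $m$ prime to $e$, and $\ind(X)$
and $\ind(Y)$ generate the same ideal of $\Z[1/e]$.
\end{cor}

For example, two closed subvarieties of a variety that have isomorphic
complements have the same index, up to a power of $e$. Example
\ref{special} now gives the dimension theorem of \cite{MP} for all
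$\ell$-special fields.

\begin{cor}\label{specialdim}
Let $k$ be $\ell$-special, and take $m=\ell$. Then $\nu$ factors
through $\Ko$, and the class of $X$ in $\Ko[\LL^{-1}]$ determines the
dimension of the Zariski closure of $X(k)$. This class is zero only if
$X(k)=\emptyset$.
\end{cor}

\begin{example}
Let $Q$ be a smooth conic without rational points, with $e\neq2$. For
$m=2$ we have $\nu(Q,t)=0$ and $\nu(\PP^1,t)=1+t$. For $m=4$ we have
$\nu(Q,t)=1+t$ and $\nu(\PP^1,t)=2+2t$.
\end{example}

\begin{rem}
Let $k=\R$ and $m=2$, and let $P$ be smooth and projective.
Intersection numbers mod 2 can be computed on $P(\R)$ by \cite{BH}.
Thus $N_i(P)$ is a quotient of the algebraic part of
$H_i(P(\R);\Z/2)$. The polynomial $\nu$ is therefore related to the
virtual Poincar\'e polynomial $\beta$ of \cite{MP}, but it is a
different invariant. For a smooth plane cubic with two real
components, $\nu=1+t$ and $\beta=2+2t$.

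In general $\nu$ is not multiplicative. If $E$ is a complex elliptic
curve and $m$ is an odd prime, then $\nu(E,t)=1+t$, while the two
factors and the diagonal of $E\times E$ are independent in
$N_1(E\times E)$.
\end{rem}

\section{Injective morphisms}
\label{injective}

\begin{defn}
The \emph{coincidence variety} $C_f$ of a morphism $f:Y\to X$ is the
complement of the diagonal in $Y\times_XY$, with its reduced
structure. We say that $f$ is \emph{injective mod $m$} if $C_f$ is
anisotropic.
\end{defn}

If $k$ is $\ell$-special, then $f$ is injective mod $\ell$ if and only
if it is injective on $Y(k)$.

Call a morphism of smooth irreducible varieties a \emph{covering} if
it is a finite flat radicial surjection followed by a finite \'etale
surjection. In characteristic zero the first factor is an isomorphism.

\begin{prop}\label{covering}
Let $g:V\to U$ be a covering that is injective mod $m$, and suppose
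that $V$ is isotropic. Then the degree of $g$ is prime to $\ell$, and
$g_*:H_i^j(V)\to H_i^j(U)$ is an isomorphism for all $i$ and $j$.
\end{prop}

\begin{proof}
Let $d$ be the degree of $g$, so that $g_*g^*=d$. Suppose first that
$g$ is radicial. Then $d$ is a power of $e$, and $g_*$ is injective on
the groups of cycles in (M2). From $g_*g^*g_*=dg_*$ we get
$g^*g_*=d$, and the assertion follows. Since $k$ is perfect, a
radicial surjection preserves the degrees of closed points, both on
$V$ and on the coincidence variety. So it remains to treat the case in
which $g$ is \'etale.

In this case $V\times_UV$ is the disjoint union of the diagonal and
$C_g$, and the projections $p_1,p_2:C_g\to V$ are finite and \'etale
of degree $d-1$. Choose a closed point $v\in V$ whose degree is not
divisible by $m$. The fibre $p_1^{-1}(v)$ lies in $C_g$, so $m$
divides $(d-1)\deg v$. Hence $d\equiv1\pmod\ell$, and $g_*g^*$ is an
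automorphism of $H_i^j(U)$.

The base change formula for cycles gives
\begin{equation*}
g^*g_*=\mathrm{id}+p_{2*}p_1^*
\end{equation*}
on $M^c(V)$. On $H_i^j(V)$ the last term factors through $H_i^j(C_g)$,
which is zero by Proposition \ref{homology}(b). So $g^*g_*$ is the
identity of $H_i^j(V)$.
\end{proof}

\begin{thm}\label{invariance}
Let $f:Y\to X$ be injective mod $m$. There is a constructible set
$B\subset f(Y)$ such that $\nu(B,t)=\nu(Y,t)$, and such that every
closed point $x\in B$ is the image of a closed point $y\in Y$ with
$[k(y):k(x)]$ prime to $\ell$.
\end{thm}

\begin{proof}
There is a stratification of $Y$ in which each stratum $S$ is of one
of two types:
\begin{enumerate}
\item[(i)] $f(S)$ is a smooth locally closed subvariety of $X$, and
$S\to f(S)$ is a covering;
\item[(ii)] the nonempty fibres of $f|_S$ over closed points, with
their reduced structure, are smooth of pure positive dimension.
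\end{enumerate}
By Noetherian induction it is enough to see that an irreducible
subvariety $S$ has a dense open subset of one of these types. Let $Z$
be the closure of $f(S)$. If $k(S)$ is finite over $k(Z)$, we factor
this extension through its maximal separable subextension and shrink
$Z$, obtaining type (i). Otherwise, after a finite purely inseparable
extension of $k(Z)$, the reduced generic fibre becomes generically
smooth. Spreading out gives type (ii), because a radicial base change
does not change the residue fields of closed points.

A stratum $S$ of type (ii) is anisotropic. To see this, let $y\in S$
be a closed point, and let $F$ be the reduced fibre of $f|_S$ through
$y$, with scalars extended from $k(f(y))$ to $k(y)$. Then $F$ is a
smooth $k(y)$-variety of pure positive dimension, and $y$ defines a
rational point of it. By Lemma \ref{moving}, $F\setminus\{y\}$ has
index $1$ over $k(y)$, hence index $\deg y$ over $k$. It maps to $C_f$
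by $y'\mapsto(y,y')$. Therefore $m$ divides $\deg y$.

Let $S_1,\dots,S_q$ be the isotropic strata, and let $U_a=f(S_a)$.
These strata are of type (i). By Proposition \ref{covering}, the
degree $d_a$ of $S_a\to U_a$ is prime to $\ell$, and
\begin{equation*}
\nu(Y,t)=\sum_a\nu(S_a,t)=\sum_a\nu(U_a,t).
\end{equation*}
Let $x$ be a closed point of $U_a\cap U_b$, with $a\ne b$. The product
over $k(x)$ of the fibres of $S_a$ and $S_b$ at $x$ is a finite scheme
of degree $d_ad_b\deg x$ over $k$, supported on $C_f$. So $m$ divides
$\deg x$. Thus $U_a\cap U_b$ is anisotropic.

Put $B=\bigcup_aU_a$. Since $\nu$ is additive and vanishes on
anisotropic constructible sets, $\nu(B,t)=\sum_a\nu(U_a,t)=\nu(Y,t)$.
The fibre of $S_a$ over a closed point $x\in U_a$ has degree $d_a$
over $k(x)$, so it contains a point whose degree over $k(x)$ is prime
to $\ell$.
\end{proof}

\begin{thm}\label{main}
Let $k$ be any field, and let $f:Y\to X$ be a morphism of varieties
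over $k$. Suppose that $Y=X$, or more generally that $[Y]=[X]$ in
$\Kv[\LL^{-1}]$.
\begin{enumerate}
\item[(a)] Let $m=\ell^r$, with $\ell\ne e$, be a divisor of
$\ind(C_f)$. Then every closed point $x\in X$ whose degree is not
divisible by $m$ is the image of a closed point $y\in Y$ with
$[k(y):k(x)]$ prime to $\ell$.
\item[(b)] $\ind(C_f)$ divides $\ind(X\setminus f(Y))$ in $\Z[1/e]$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $k$ is perfect. In (a), let $B$ be the set given by
Theorem \ref{invariance}. By Theorem \ref{degree}(b) we have
$\nu(X,t)=\nu(Y,t)$, so
\begin{equation*}
\nu(X\setminus B,t)=\nu(X,t)-\nu(Y,t)=0.
\end{equation*}
By Theorem \ref{degree}(c), $X\setminus B$ is anisotropic. Hence
$x\in B$, which proves (a). In particular, every prime power that is
prime to $e$ and divides $\ind(C_f)$ also divides
$\ind(X\setminus f(Y))$. This is (b).
\end{proof}

A \emph{piecewise regular self-map} of $X$ is a morphism
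$\bigsqcup_aX_a\to X$, where the $X_a$ form a finite partition of $X$
into locally closed subvarieties. It induces a map $X(k)\to X(k)$.

\begin{cor}\label{AG}
Let $k$ be an $\ell$-special field, $\ell\ne\operatorname{char}k$. An
endomorphism of $X$, or more generally a piecewise regular self-map of
$X$, that is injective on $X(k)$ is surjective on $X(k)$.
\end{cor}

\begin{proof}
Apply Theorem \ref{main}(a) with $m=\ell$, and note that $k$ has no
nontrivial extension of degree prime to $\ell$.
\end{proof}

For $k$ algebraically closed this is the theorem of Ax and
Grothendieck. For $k=\R$ and $\ell=2$ it contains the theorem of Borel
and Kurdyka, with a proof that makes no use of the topology of
$X(\R)$.

\begin{example}
Let $f$ be an endomorphism of a variety $X$ over $\Q$ that is
injective on $X(K)$ for all number fields $K$ of odd degree. By
Theorem \ref{main}(a), every point of $X$ over such a field has a
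preimage over another such field. The map $x\mapsto x^3$ of the affine
line satisfies the hypothesis, since its coincidence variety has index
$2$.
\end{example}

\begin{example}
Let $h\in k[x]$ be irreducible of degree $d$, and let
$f(x,y)=(x,h(x)y)$ on $\A^2$. Then $C_f$ and the complement of the
image both have index $d$. So the divisibility in Theorem
\ref{main}(b) cannot be improved.
\end{example}

\section{Rational points and Galois groups}
\label{galois}

We now ask how far Corollaries \ref{specialdim} and \ref{AG} extend
beyond $\ell$-special fields. In this section $k$ is arbitrary, $k^s$
is a separable closure of $k$, and $G=\operatorname{Gal}(k^s/k)$. The
prime $\ell$ is no longer fixed, and it may equal the characteristic.

\begin{prop}\label{nilpotent}
If $G$ is not pronilpotent, then some smooth affine variety $X$ over
$k$ has an endomorphism that is injective but not surjective on
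$X(k)$.
\end{prop}

\begin{proof}
By Weil restriction, we may replace $k$ by a finite separable
extension. By Schmidt's theorem (\cite{huppert}, III.5.2), a finite
nonnilpotent group whose proper subgroups are all nilpotent has a
quotient $V\rtimes\Z/q$, where $q\neq\ell$ are primes and $V$ is a
nontrivial simple $\F_\ell[\Z/q]$-module. So we may assume that $G$
has such a quotient. Then $H^0(k,V)=0$. Moreover $H^1(k,V)\ne0$,
because the projection $V\rtimes\Z/q\to V$ is a cocycle that is
nonzero on $V$.

Suppose that $\ell=\operatorname{char}k$. By Galois descent,
$\Hom_{\F_\ell}(V,k^s)$ has a nonzero $G$-invariant element. It is
injective since $V$ is simple, so we regard $V$ as a submodule of
$k^s$. The additive polynomial $\prod_{v\in V}(x-v)$ has coefficients
in $k$. On $k$ its kernel is $H^0(k,V)=0$ and its cokernel is
$H^1(k,V)\neq0$.

Suppose that $\ell\ne\operatorname{char}k$. We may identify $V$ with a
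finite field $F$, on which $G$ acts by a character $\psi:G\to F^*$.
Let $s=|F^*|$ and $O=\Z[\zeta_s]$. Choose a prime $\lambda$ of $O$
above $\ell$ and an isomorphism $O/\lambda\simeq F$. Let $\chi$ be the
cyclotomic character mod $\ell$, and lift $\psi\chi^{-1}$ to a
character $\rho$ with values in the $s$th roots of unity of $O$. Let
$T$ be the torus whose cocharacter lattice is $O$, with $G$ acting by
$\rho$.

Choose $h\geq1$ such that $\lambda^h$ is principal, with generator
$\pi$. Then $\pi$ is an \'etale isogeny $T\to T$. As $\ell$ is
unramified in $O$, its kernel is
$K=(O/\lambda^h)\otimes\mu_{\ell^h}$, a successive extension of copies
of $V$. Hence $H^0(k,K)=0$, and $H^1(k,K)$ contains $H^1(k,V)$. In the
exact sequence
\begin{equation*}
0\to T(k)\xrightarrow{\ \pi\ }T(k)\to H^1(k,K)\to H^1(k,T),
\end{equation*}
the last group is killed by $s$, which is prime to $\ell$, so the last
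map is zero. Thus $\pi$ is injective but not surjective on $T(k)$.
\end{proof}

A profinite group is \emph{hypoelementary} if, for some prime $\ell$,
it has a closed normal pro-$\ell$ subgroup with procyclic quotient.
This can be tested on finite quotients, because a noncyclic finite
quotient leaves only finitely many choices for $\ell$. A
hypoelementary group has a nonprocyclic Sylow subgroup for at most one
prime. So the next theorem applies to all number fields and all
$p$-adic fields. For the classes of the tori that occur in its proof,
compare \cite{rokaeus}.

\begin{thm}\label{paradox}
Suppose that $G$ is not hypoelementary.
\begin{enumerate}
\item[(a)] There are varieties $X$ and $Y$ with $[X]=[Y]$ in $\Kv$,
such that $X(k)\ne\emptyset$ and $Y(k)=\emptyset$.
\item[(b)] For some $n$ there is a piecewise regular self-map of
$\A^n$ that is injective but not surjective on $k^n$.
\end{enumerate}
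\end{thm}

\begin{proof}
The field $k$ is infinite, since $G$ is not procyclic. Let $\Gamma$ be
a finite quotient of $G$ that is not hypoelementary. Counting fixed
points embeds the Burnside ring of $\Gamma$, with finite index, in the
ring of integer-valued functions on conjugacy classes of subgroups. So
there are finite $\Gamma$-sets $A$ and $B$ with
\begin{equation*}
|A^H|=|B^H|\ \text{ for all subgroups }H\ne\Gamma,
\qquad |A^\Gamma|\ne|B^\Gamma|.
\end{equation*}
By Conlon's theorem (\cite{conlon}; \cite{CR}, \S81), two
$\Gamma$-sets with the same number of fixed points under every
hypoelementary subgroup have isomorphic permutation modules over the
$p$-adic integers, for all $p$. Thus the lattices $\Z[A]$ and $\Z[B]$
lie in the same genus. Two lattices in the same genus have isomorphic
$N$-fold direct sums for some $N\geq1$ \cite{jacobinski}. Replacing
$A$ and $B$ by $N$ copies of themselves, we may assume that
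$\Z[A]\simeq\Z[B]$.

Let $n=|A|=|B|$. Let $\prod_iK_i$ be the \'etale $k$-algebra
corresponding to $A$, where the $K_i$ are fields of degrees $a_i$, and
identify its underlying affine space with $\A^n$. The units form an
open subvariety $T_A\subset\A^n$, which is the torus with character
lattice $\Z[A]$. Let $S_A\subset\A^n$ be the union of the linear
subspaces on which one of the components in $K_i$ vanishes. Then
\begin{equation*}
\A^n=T_A\sqcup S_A\sqcup W_A,
\end{equation*}
where $W_A$ has no rational points. Define $b_j$, $T_B$, $S_B$, $W_B$
in the same way. Then $T_A\simeq T_B$.

Call a subset $S$ of $\A^n$ \emph{linear} if it is a Boolean
combination of affine subspaces defined over $k$. By inclusion and
exclusion, $[S]=p_S(\LL)$ for a polynomial $p_S$. By Theorem
\ref{degree}, $p_S$ equals $\nu(S,t)$ for any prime $m\ne e$. If $S$
is nonempty it has rational points, and $p_S$ has degree $\dim S$ and
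positive leading coefficient. We have
\begin{equation*}
p_{S_A}=t^n-\prod_i(t^{a_i}-1),\qquad
p_{S_B}=t^n-\prod_j(t^{b_j}-1).
\end{equation*}
The product $\prod(t^{a_i}-1)$ determines the $a_i$, as one sees by
looking at a root of largest order and using induction. The number of
$a_i$ equal to $1$ is $|A^\Gamma|$. Hence $p_{S_A}\ne p_{S_B}$, and we
may assume that $p_{S_B}-p_{S_A}$ has positive leading coefficient.

We now cut $S_A$ into pieces and move them into $S_B$. Let $S$ and
$S'$ be linear sets such that $S\ne\emptyset$ and $p_{S'}-p_S$ has
positive leading coefficient. Then $\dim S'\geq\dim S$. So there are
affine subspaces $E$ and $E'$ of dimension $\dim S$ that meet $S$ and
$S'$, respectively, in dense subsets of $E$ and $E'$. Choose an affine
isomorphism $\varphi:E\to E'$. Remove
$D=S\cap\varphi^{-1}(S'\cap E')$ from $S$, and remove $\varphi(D)$
from $S'$. This preserves $p_{S'}-p_S$ and lowers either the degree or
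the leading coefficient of $p_S$. Starting from $(S_A,S_B)$, we
exhaust $S_A$ in finitely many steps. We obtain a piecewise
isomorphism $S_A\to S_B\setminus R$, where $R$ is a linear set with
$p_R\ne0$. Thus $R(k)\ne\emptyset$.

Comparing the two partitions of $\A^n$ gives $[W_A]=[R]+[W_B]$. This
proves (a), with $Y=W_A$ and $X$ the disjoint union of $W_B$ and
locally closed pieces of $R$. For (b), combine $T_A\simeq T_B$ and
$S_A\to S_B\setminus R$ with the inclusion of $W_A$ in $\A^n$. The
resulting map is injective on $k^n$ and misses $R(k)$.
\end{proof}

A pronilpotent group is the product of its Sylow subgroups. So
Proposition \ref{nilpotent} and Theorem \ref{paradox} give the
following partial converse to Corollary \ref{AG}.

\begin{cor}\label{converse}
Suppose that every piecewise regular self-map of a variety over $k$
that is injective on rational points is surjective on rational points.
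Then $G$ is the product of a pro-$\ell$ group, for some prime $\ell$,
and a procyclic group.
\end{cor}

The remaining cases, in which there is a procyclic factor, cannot be
decided from $G$ alone, and we do not classify them.

\begin{example}
A finite field has $G=\widehat\Z$ and satisfies the hypothesis of
Corollary \ref{converse}. The field $k=\C((s))$ has the same Galois
group and does not. Let $v$ be its valuation, and consider the
endomorphism
\begin{equation*}
f(x)=x\,\frac{x^3+s^2}{x^3+s}
\end{equation*}
of $\PP^1$. It fixes $\infty$ and has no other pole over $k$. If
$v(x)\leq0$, then $v(f(x))=v(x)$. If also $v(y)\leq0$ and $y\neq x$,
then
\begin{equation*}
\frac{f(x)-f(y)}{x-y}=1+(s^2-s)\frac{s-xy(x+y)}{(x^3+s)(y^3+s)}
\end{equation*}
is a unit. If $x=sz$ with $v(z)\geq0$, then $f(x)=s^2(z+su(z))$, where
$u$ is a rational function with $v(u(z)-u(z'))\geq v(z-z')$ and
$u(0)=0$. So $f$ is injective on $\PP^1(k)$, and it takes no value of
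valuation $1$.
\end{example}

The hypothesis of Theorem \ref{paradox}(a), on the other hand, is
exactly the right one for pseudo algebraically closed fields. These
are the fields over which every geometrically irreducible variety has
a rational point.

\begin{prop}\label{pac}
Let $k$ be pseudo algebraically closed of characteristic zero. The
class of $X$ in $\Ko$ determines the dimension of the Zariski closure
of $X(k)$, for all $X$, if and only if $G$ is hypoelementary.
\end{prop}

\begin{proof}
The condition is necessary by Theorem \ref{paradox}(a). Suppose that
it holds. Then $G$ has a normal Sylow $\ell$-subgroup with procyclic
quotient. Let $k'$ be the fixed field of this subgroup, which is
$\ell$-special, and let $c$ be a topological generator of
$\operatorname{Gal}(k'/k)$. Take $m=\ell$. For $P$ smooth and
projective over $k$, the element $c$ acts on $N_i(P_{k'})$ with order
prime to $\ell$. Let $\tau_i(P)\in\C$ be its Brauer character, and put
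$\tau(P,t)=\sum_i\tau_i(P)t^i$.

For a blow-up with smooth center $Z$ and exceptional divisor $E$, the
Chow motives of $\bl_ZP\sqcup Z$ and $P\sqcup E$ are isomorphic over
$k$. Hence $\tau(\bl_ZP,t)-\tau(E,t)=\tau(P,t)-\tau(Z,t)$. By
Bittner's theorem \cite{bittner}, these relations and
$[\emptyset]=0$ present $\Kv$ in terms of smooth projective varieties.
So $\tau$ extends to a group homomorphism $\Kv\to\C[t]$.

We claim that $\tau$ vanishes on every variety over a finite extension
$L\neq k$, regarded as a $k$-variety. It suffices to check this for
$P$ smooth and projective over $L$. If $L\otimes_kk'$ is a field, then
$P_{k'}$ is anisotropic and $N_i(P_{k'})=0$. Otherwise $c$ permutes
the factors of $L\otimes_kk'$ cyclically without fixing any of them.
It permutes the corresponding summands of $N_i(P_{k'})$ in the same
way, so $\tau_i(P)=0$.

Now let $S$ be smooth and irreducible of dimension $n$. If $S$ is not
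geometrically irreducible, it is a variety over some $L\ne k$, so
$S(k)=\emptyset$ and $\tau(S,t)=0$. Otherwise $S(k)$ is dense in $S$.
In that case (N3) gives $\tau_n(P)=1$ for a smooth projective
compactification $P$ of $S$, and by induction on dimension $\tau(S,t)$
is monic of degree $n$. Stratifying $X$, we see that the degree of
$\tau(X,t)$ is the dimension of the closure of $X(k)$. In particular,
$\tau$ factors through $\Ko$.
\end{proof}

\begin{rem}
In characteristic $p>0$ we have not proved the $p$-primary part of
Theorem \ref{main}(b). The argument would require (M1)--(M5) without
inverting $p$, and these results are available only under the
assumption of resolution of singularities.
\end{rem}

\end{document}
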